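\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Def}{Definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Rmk}{Remark}
\newtheorem{Cor}{Corollary}
\newtheorem{Pro}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\begin{frontmatter}

\title{Triangles, failure of strong spatial mixing and\\ Ollivier's Ricci curvature for graph colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the folklore conjecture that random proper $q$-colorings have strong spatial mixing on all graphs of maximum degree $\Delta$ as soon as $q\geq\Delta+2$. There is an absolute constant $\delta>0$ such that strong spatial mixing fails for all large $\Delta$ and all $q$ between $\Delta$ and $(1+\delta)\Delta$. Since it holds on trees for $q\geq\Delta+3$, trees are not the worst case for colorings. The failure is caused by triangles. Our graphs are assembled from trees and complete graphs, the two extreme cases in the Jost-Liu comparison between curvature and local clustering. For the associated list colorings, we also obtain an upper bound on Ollivier's Ricci curvature of local Markov chains, and we show that coupling independence and uniform zero-freeness fail.
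\end{abstract}

\end{frontmatter}

\section{Introduction}

Color the neighbors of a vertex $x$ properly with $q$ colors, and count the colors that are left for $x$. If the neighbors are pairwise nonadjacent, they may repeat colors. If any two of them form a triangle with $x$, no repetition is possible, and exactly $q-d_x$ colors remain, where $d_x$ is the degree of $x$. So the triangles at $x$ affect how information about colors passes through $x$. Jost and Liu \cite{JL} showed that triangles, viewed as overlaps between the neighborhoods of adjacent vertices, control Ollivier's Ricci curvature \cite{Oll} of a graph. Trees lie at one end of their scale and complete graphs at the other. Both kinds of graph appear in our answer to a question about the decay of correlations.

Fix the colors of some vertices and choose a proper $q$-coloring of the remaining ones uniformly at random. \emph{Strong spatial mixing} means that the law of the color of a vertex hardly changes when the fixed colors far from it are changed, whatever colors have been fixed nearby (Definition \ref{ssm} below). This property underlies many algorithms for approximate counting. For the hard-core model, Weitz \cite{Weitz} proved that the regular tree is the worst case for it among all graphs of a given maximum degree. Sly \cite{Sly} constructed a special multi-spin system for which the tree is not the worst case, but for colorings the question has remained open.

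On the $\Delta$-regular tree, correlations between colors persist for $q\leq\Delta$, see Brightwell-Winkler \cite{BW}. For large $\Delta$ and $q\geq\Delta+1$, the Gibbs measure is unique by a theorem of Jonasson \cite{Jon}. Chen-Liu-Mani-Moitra \cite{CLMM} proved strong spatial mixing on all trees of maximum degree $\Delta$ for $q\geq\Delta+3$. The folklore conjecture is that general graphs behave in the same way, so that $q\geq\Delta+2$ colors always suffice; see \cite{Weitz, GKM, CLMM, LMP} for background. Our main result, proved in Section \ref{loop}, shows that even $\Delta+o(\Delta)$ colors do not suffice.

\begin{Thm}\label{main}
There are absolute constants $\delta>0$ and $\Delta_0$ with the following property. For all integers $\Delta\geq\Delta_0$ and $\Delta\leq q\leq(1+\delta)\Delta$, there is $\eta>0$ such that for every $h\geq1$ one can find
\begin{itemize}
\item a finite connected graph of maximum degree at most $\Delta$, with a vertex $o$,
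\item two extendable $q$-colorings $\xi,\xi'$ of a set of vertices, which differ only at vertices of distance at least $h$ from $o$,
\end{itemize}
for which the conditional laws of the color of $o$ satisfy
\begin{equation}
\|\mu_o^{\xi}-\mu_o^{\xi'}\|_{TV}\geq\eta .
\end{equation}
Every block of the graph is a single edge or a complete graph.
\end{Thm}

We know of no earlier example with $q\geq\Delta+2$. Together with \cite{CLMM}, the theorem shows that the analogue of Weitz's theorem for colorings is false.

Here is the mechanism. We take two sets of $k$ colors, and at some vertex we give the colors in them the probabilities $p+s$ and $p-s$ respectively. Such a signal has an amplitude $s$, a width $k$ and a level $p$. A first tree multiplies the amplitude by $3/2$, at the expense of the width. A second tree increases the width with almost no loss of amplitude, but it needs a very low level and it returns a higher one. With trees alone, this has to stop. A complete graph, however, can lower the level by an arbitrarily large factor while losing only a factor $9$ in amplitude. So all three quantities can be restored, with a net gain in amplitude, and the construction can be repeated indefinitely.

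Curvature also enters at the level of the space of colorings. The coupling arguments of Jerrum \cite{Jer}, Bubley-Dyer \cite{BD}, Vigoda \cite{Vig} and Carlson-Vigoda \cite{CV} give lower bounds of order $1/N$ for Ollivier's curvature of a local Markov chain. Here $N$ is the number of vertices, and the metric is comparable to the Hamming distance. In Section \ref{curv}, we use Kantorovich duality, as in \cite{JL}, to bound the curvature from above. For the list colorings behind Theorem \ref{main}, every such chain and metric has curvature at most $O(N^{-1-\gamma})$ for some $\gamma>0$, although every vertex $v$ has at least $(1+\delta)d_v$ colors in its list.

In the positive direction, Dobrushin's criterion gives decay of correlations on all graphs for $q>2\Delta$, see Salas-Sokal \cite{SS}. On triangle-free graphs, about $1.763\Delta$ colors suffice, by Goldberg-Martin-Paterson \cite{GMP} and Gamarnik-Katz-Misra \cite{GKM}. Liu-Mani-Pernice \cite{LMP} found obstacles to extending Weitz's reduction to multi-spin systems. For the Glauber dynamics and large $\Delta$, rapid mixing was recently proved for $q\geq(1+\varepsilon)\Delta$ on graphs of girth at least five by Chen-Liu \cite{CL}, and for $q\geq(1+1/e+\varepsilon)\Delta$ on all graphs by Yang \cite{Yang}.

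Theorem \ref{main} does not contradict the conjecture that the Glauber dynamics mixes rapidly for $q\geq\Delta+2$. It uses precolored vertices close to $o$, as strong spatial mixing allows, so it does not decide uniqueness of the Gibbs measure when there are neither lists nor precolored vertices. Our value of $\delta$ is explicit but extremely small.

All graphs are simple and, unless we say otherwise, finite. We write $[q]=\{1,\dots,q\}$, and $\sharp(x,y)$ denotes the number of triangles containing the edge $xy$.

\section{Spatial mixing, messages and Ollivier's Ricci curvature}

This section collects the definitions and the standard recursion on which our calculations rest.

\subsection{Strong spatial mixing and lists}

Let $\mu$ be the uniform measure on the proper $q$-colorings of a graph $G=(V,E)$. A coloring $\xi$ of $\Lambda\subset V$ is \emph{extendable} if it is the restriction of a proper $q$-coloring of $G$. In that case, $\mu_v^\xi$ denotes the law of the color of $v$ under $\mu$, conditioned on $\xi$.

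\begin{Def}\label{ssm}
Proper $q$-colorings have strong spatial mixing on a class of graphs if there is a sequence $a_h\to0$ such that
$$\|\mu_v^\xi-\mu_v^{\xi'}\|_{TV}\leq a_h$$
for every graph in the class, every vertex $v$, and all extendable colorings $\xi,\xi'$ of a common set which differ only at vertices of distance at least $h$ from $v$.
\end{Def}

\begin{Rmk}
This is the notion used in \cite{Weitz, GKM, CLMM}. One usually asks for exponential decay of $a_h$, and Theorem \ref{main} excludes every rate. On lattices, one often lets $\xi$ and $\xi'$ differ at a single vertex only. On graphs of exponential growth that is a weaker requirement, and we do not consider it.
\end{Rmk}

A \emph{list graph} is a graph with a set $L(v)\subset[q]$ at each vertex. Its colorings are the proper colorings $\sigma$ with $\sigma_v\in L(v)$ for all $v$. The \emph{slack} of $v$ is $|L(v)|-d_v$. All our slacks will be positive, so that every proper partial coloring from the lists can be completed greedily.

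Lists can be imposed by precolored vertices. For each $v$ and each $c\in[q]\setminus L(v)$, attach to $v$ a pendant vertex of color $c$. Conditioned on these colors, a uniform proper $q$-coloring is a uniform coloring of the list graph. The new degree of $v$ is
\begin{equation}\label{pin}
q-(|L(v)|-d_v).
\end{equation}

\subsection{Messages and gadgets}

Let $H$ be a list graph with a root $o$. We allow positive weights on the colors at each vertex; a coloring then has probability proportional to the product of its weights. The \emph{message} of $H$ is the law $p_o$ of the color of $o$, extended by zero outside $L(o)$.

Suppose that $H$ is joined to a vertex $v$ of another graph by the single edge $ov$. Summing over the colorings of $H$ multiplies the weight of the color $c$ at $v$ by $1-p_o(c)$, up to a factor independent of $c$. In particular, if a new root $x$ is joined to the roots $y$ of several disjoint graphs, then
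\begin{equation}\label{rec}
p_x(c)=\frac{\prod_y(1-p_y(c))}{\sum_{c'\in L(x)}\prod_y(1-p_y(c'))},\qquad c\in L(x).
\end{equation}
If the messages depend on a parameter, differentiation gives
\begin{equation}\label{der}
\dot p_x(c)=p_x(c)\Big(u(c)-\sum_{c'}p_x(c')u(c')\Big),\qquad
u(c):=-\sum_y\frac{\dot p_y(c)}{1-p_y(c)}.
\end{equation}

We say that $H$ is \emph{marked with width $k$} if two disjoint sets $C^+,C^-\subset L(o)$ of size $k$ are given, on which the message takes constant values $p^+$ and $p^-$. We always have $k\geq2$, so that $p^\pm\leq1/2$. By passing to subsets, the width can be decreased without changing $p^\pm$.

\begin{Def}
A gadget of input width $k$ and output width $k'$ is a rooted list graph, together with two disjoint marked sets of $k'$ colors in the list of its root and a finite family of ports. A port consists of a vertex $v$ and an ordered pair $(A^+,A^-)$ of disjoint subsets of $L(v)$, each of size at most $k$.
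\end{Def}

A gadget is applied to a marked graph $H$ of width $k$ as follows. For every port, we take a new copy of $H$ and rename all its colors by a permutation of $[q]$, so that
$$A^+\subset C^+,\qquad A^-\subset C^-,\qquad L(o)\cap L(v)=A^+\cup A^-.$$
Then we join its root $o$ to $v$. Such a permutation exists if all lists have size at most $q/2$, which we will arrange. We fix it once and for all in terms of the port, $L(o)$ and $C^\pm$. The effect of the port is to multiply the weights at $v$ by $1-p^\pm$ on $A^\pm$, and to leave the other weights at $v$ unchanged.

When computing slacks in a gadget, we count one edge for each port and one additional edge at the root. Then these slacks remain valid when gadgets are applied one after another.

In each gadget below, the output message is constant on each of the two marked sets. Its values there are given by a smooth map $\Phi(p^+,p^-)$, and exchanging the two inputs exchanges the two outputs. Both facts will be evident from the symmetry of the construction. Consequently,
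\begin{equation}\label{gain}
\Phi(p,p)=(p',p'),\qquad \frac{d}{ds}\Big|_{s=0}\Phi(p+s,p-s)=(g,-g)
\end{equation}
for some numbers $p'$ and $g$. We call $p$ the \emph{input level}, $p'$ the \emph{output level} and $g$ the \emph{gain}. By the chain rule, gains multiply under composition. From now on, a dot denotes the derivative at $s=0$ in (\ref{gain}).

\subsection{Ollivier's Ricci curvature}

Let $(\Omega,\rho)$ be a finite metric space. The transportation distance $W_1(\nu,\nu')$ is the minimum of $\E\rho(X,X')$ over all couplings of $\nu$ and $\nu'$. Kantorovich duality (see \cite{Vil}) states that
\begin{equation}\label{kant}
W_1(\nu,\nu')=\max_{\Lip(\psi)\leq1}\left(\E_\nu\psi-\E_{\nu'}\psi\right).
\end{equation}

\begin{Def}[Ollivier \cite{Oll}]
The curvature of a Markov kernel $P$ on $(\Omega,\rho)$ is
$$\kappa:=\min_{\sigma\neq\tau}\left(1-\frac{W_1(P(\sigma,\cdot),P(\tau,\cdot))}{\rho(\sigma,\tau)}\right).$$
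\end{Def}

By (\ref{kant}), every function $\psi$ on $\Omega$ satisfies
\begin{equation}\label{lip}
\Lip(P\psi)\leq(1-\kappa)\Lip(\psi).
\end{equation}

\section{Spatial mixing and triangles}

We first construct two gadgets without triangles, then one that is a complete graph, and finally we combine them.

\subsection{Trees}

The first gadget trades width for amplitude.

\begin{Pro}\label{amp}
Let $k=100k'$. There is a gadget of input width $k$ and output width $k'$ whose gain is at least $3/2$ at every input level. It is a tree, its slacks are at least $k'-1$, and its lists have size at most $2k$.
\end{Pro}

\noindent\texttt{Proof:} Take disjoint sets $B,S^+,S^-$ with $|B|=k$ and $|S^\pm|=k'$. The root $x$ has the list $B\cup S^+\cup S^-$ and the marked sets $S^\pm$. It has $k/2$ children of each of the following two types:
\begin{itemize}
\item type $y^+$ has the list $B\cup S^+$ and $k$ ports $(S^+,B)$;
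\item type $y^-$ has the list $B\cup S^-$ and $k$ ports $(B,S^-)$.
\end{itemize}
Every vertex has degree $k+1$, which gives the claim about slacks. Exchanging $p^+$ and $p^-$ exchanges the roles of the two types.

Put $\ell=k+k'$ and $\zeta=1-1/\ell$. At $s=0$, each child has the uniform message $1/\ell$ on its list. At $y^+$, the function $u$ in (\ref{der}) equals $-k/(1-p)$ on $S^+$ and $k/(1-p)$ on $B$. Hence, for $c\in S^+$,
$$\dot p_{y^+}(c)=-\frac1\ell\cdot\frac{k}{1-p}\left(1+\frac{k-k'}{\ell}\right)=-\frac{2k^2}{\ell^2(1-p)}.$$
At $y^-$, all signs are reversed. In particular, $\dot p_{y^+}+\dot p_{y^-}=0$ on $B$.

At the root, a color of $B$ has weight $\zeta^k$ and a color of $S^\pm$ has weight $\zeta^{k/2}$. So
$$p'=\frac{1}{k\zeta^{k/2}+2k'}.$$
The function $u$ at the root vanishes on $B$ and equals $\pm k^3/(\ell^2(1-p)\zeta)$ on $S^\pm$. Its mean under $p_x$ is zero. Since $\zeta^{k/2}\leq e^{-50/101}<0.61$, we get
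$$g=\frac{p'k^3}{\ell^2(1-p)\zeta}\geq\frac{(k/\ell)^2}{\zeta^{k/2}+2k'/k}\geq\frac{1}{1.01^2\cdot0.63}>\frac32 .$$
\hfill$\Box$

The second gadget increases the width by a relative amount of about $1/m$, while the relative loss in amplitude is only of order $1/m^2$.

\begin{Pro}\label{wide}
Let $m\geq3$, let $k$ be a multiple of $m-1$, and put $k'=km/(m-1)$. Let $b\geq2m^2k'$ be a multiple of $m$. There is a gadget of input width $k$ and output width $k'$ such that, at every input level $p\leq1/(m^2b)$,
$$g\geq1-\frac7{m^2},\qquad p'\leq\frac4b .$$
It is a tree, its slacks are at least $2k-1$, and its lists have size at most $2b$.
\end{Pro}

\noindent\texttt{Proof:} Take disjoint sets $B,S^+,S^-$ with $|B|=b$ and $|S^\pm|=k'$. Divide each of $S^+$ and $S^-$ into $m$ equal parts. Let $S_i^\pm$ be $S^\pm$ with its $i$-th part removed, so that $|S_i^\pm|=k$.

The root $x$ has the list $B\cup S^+\cup S^-$ and the marked sets $S^\pm$. For each $i=1,\dots,m$, it has $b/m$ children with the list $B\cup S_i^+\cup S_i^-$, each of which has $b$ ports $(S_i^+,S_i^-)$. Every vertex has degree $b+1$, which gives the claim about slacks.

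Put $\varepsilon=m^{-2}$, $\lambda=1-1/m$ and $w=(1-p)^b$. At $s=0$, the message of a child of type $i$ equals
$$\beta:=\frac1{b+2kw}\ \text{ on } B,\qquad \alpha:=w\beta\ \text{ on } S_i^\pm .$$
We have $1-\varepsilon\leq1-bp\leq w\leq1$ and $2k/b\leq2k'/b\leq\varepsilon$. Therefore
\begin{equation}\label{ab}
\alpha\leq\beta\leq\frac1b,\qquad b\beta\geq1-\varepsilon,\qquad b\alpha\geq(1-\varepsilon)^2.
\end{equation}
By (\ref{der}), the derivative of this message is $\mp b\alpha/(1-p)$ on $S_i^\pm$ and zero on $B$.

Each color of $S^\pm$ lies in the lists of exactly $\lambda b$ children. So (\ref{rec}) and (\ref{der}) at the root give
$$\frac1{bp'}=\frac{(1-\beta)^b}{(1-\alpha)^{\lambda b}}+\frac{2k'}b,\qquad
g=\frac{\lambda\,(bp')\,(b\alpha)}{(1-p)(1-\alpha)}.$$
The first expression is at least $(1-1/b)^b\geq1/4$, which proves $p'\leq4/b$. By (\ref{ab}), it is at most
$$(1-\beta)^{b/m}+\varepsilon\leq e^{-(1-\varepsilon)/m}+\varepsilon\leq e^{-1/m}+2\varepsilon\leq\lambda+\frac52\varepsilon .$$
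As $\lambda\geq1/2$, we conclude that
$$g\geq(1-\varepsilon)^2\frac{\lambda}{\lambda+\frac52\varepsilon}\geq(1-\varepsilon)^2(1-5\varepsilon)\geq1-7\varepsilon .$$
\hfill$\Box$

\subsection{Complete graphs}

To use Proposition \ref{wide} many times in succession, we need a signal of very low level. The next gadget supplies one. The point is that the bound on its gain does not depend on $M$.

\begin{Pro}\label{clique}
Let $M\geq6k$ be even, and put
$$\omega=\left(1-\frac1{2k}\right)^{M/2},\qquad t=\left\lceil\frac M\omega\right\rceil+2k.$$
There is a gadget of input and output width $k$ such that, at the input level $p=1/(2k)$,
$$g\geq\frac19,\qquad p'\leq\frac1M .$$
It is a complete graph on $t+1$ vertices, its slacks are at least $M/2$, and its lists have size $t+M$.
\end{Pro}

\noindent\texttt{Proof:} Take disjoint sets $B,S^+,S^-$ with $|B|=M+\lceil M/\omega\rceil$ and $|S^\pm|=k$, and put $S=S^+\cup S^-$. The root $x$ and the vertices $y_1,\dots,y_t$ are pairwise adjacent. All of them have the list $B\cup S$, of size $t+M$, and the marked sets are $S^\pm$. Each $y_i$ has $M/2$ ports $(S^+,S^-)$, and $x$ has none. The degrees are $t+M/2$ and $t+1$, which gives the claim about slacks.

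At every $y_i$, the color $c$ has the same weight $w(c)$, namely $(1-p^\pm)^{M/2}$ on $S^\pm$ and $1$ on $B$. Let $R\subset B\cup S$ be the set of colors that are not used by $y_1,\dots,y_t$. Since any two $y_i$ form a triangle with $x$, we always have $|R|=M$. Each set $R$ of this size arises from $t!$ colorings of the $y_i$, and each of these leaves $M$ choices for $x$. Therefore
\begin{equation}\label{free}
\Prob(R)\ \text{ is proportional to }\ \prod_{c\in R}\frac1{w(c)},\qquad\text{and}\qquad p_x(c)=\frac{\Prob(c\in R)}{M}.
\end{equation}
In particular, $p'\leq1/M$.

The logarithmic derivative of the product in (\ref{free}) is
$$\frac{M}{2(1-p)}X,\qquad\text{where } X:=|R\cap S^+|-|R\cap S^-|.$$
At $s=0$, the law of $R$ is invariant under all permutations of $S$, so $\E X=0$. Fix $c\in S^+$ and $c'\in S^-$. The same invariance gives
$$\E[1_{\{c\in R\}}X]=\Prob(c\in R)+(k-1)\Prob(c,c'\in R)-k\,\Prob(c,c'\in R).$$
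Hence
\begin{equation}\label{cg}
g=\frac{\Prob(c\in R,\ c'\notin R)}{2(1-p)}.
\end{equation}

It remains to bound this probability. At $s=0$, we have $w=\omega$ on $S$. So the probability that $R\cap S$ is a given set of size $j$ is proportional to $\binom{|B|}{M-j}\omega^{-j}$. The ratio of these numbers for $j+1$ and for $j$ is
$$r_j=\frac{M-j}{(\lceil M/\omega\rceil+j+1)\,\omega},\qquad 0\leq j\leq2k-1.$$
It decreases with $j$, and
$$1\geq r_j\geq\frac{M-2k+1}{M+2k+1}\geq\frac12 .$$
Now condition on $R\cap(S\setminus\{c,c'\})$, and let $j$ be the size of this set. The four possibilities for $R\cap\{c,c'\}$ have the relative weights $1,r_j,r_j,r_jr_{j+1}$. So the conditional probability that $c\in R$ and $c'\notin R$ is
$$\frac{r_j}{1+2r_j+r_jr_{j+1}}\geq\frac{r_j}{(1+r_j)^2}\geq\frac29 .$$
By (\ref{cg}), we obtain $g\geq1/9$. \hfill$\Box$

\begin{Rmk}
The proof of strong spatial mixing on trees in \cite{CLMM} rests on the contraction of a weighted $\ell^2$ norm, which is closely related to $\sum_c\dot p(c)^2/p(c)$. If the root of the input has the list $C^+\cup C^-$, the gadget of Proposition \ref{clique} multiplies this sum by at least $M/(162k)$. This factor can be arbitrarily large.
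\end{Rmk}

\begin{Rmk}
For the simple random walk on a graph, the main theorem of \cite{JL} implies that an edge $xy$ has curvature at least $3\sharp(x,y)/\max(d_x,d_y)-2$. In our gadget, $\sharp(x,y)=t-1$ and the degrees are at most $t+M/2$, so this bound is at least $1-3\omega$. Thus, for large $M/k$, the neighborhoods of adjacent vertices in the gadget overlap almost completely, and the curvature is close to its maximal value $1$.
\end{Rmk}

\subsection{Trees of complete graphs}\label{loop}

We fix the constants
\begin{gather*}
m=1000,\qquad n=51000,\qquad U=(4m^2)^{n+1}\left(\frac m{m-1}\right)^n,\\
A=U\,(2^{U/2}+2),\qquad \delta=\frac1{8A}.
\end{gather*}
Let $k$ be a positive multiple of $(m-1)^n$, and let $q\geq2Ak$. For $0\leq j\leq n$, define the integers
$$k_j=k\left(\frac m{m-1}\right)^j,\qquad b_j=(4m^2)^{n+1-j}k_n .$$
Then $b_0=Uk$ and $k_n\geq e^{n/m}k=e^{51}k>100^{11}k$. Fix disjoint sets $C^+,C^-\subset[q]$ of size $k$, and put $C=C^+\cup C^-$.

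Starting from width $k$ and level $1/(2k)$, we apply the following gadgets in order.
\begin{enumerate}
\item Apply Proposition \ref{clique} with $M=b_0$. The gain is at least $1/9$, and the output level is at most $1/b_0$.

\item For $j=1,\dots,n$, apply Proposition \ref{wide} with input width $k_{j-1}$ and $b=b_j$. Its hypotheses hold: $m-1$ divides $k_{j-1}$, $m$ divides $b_j$, we have $b_j\geq2m^2k_j$, and by induction the input level is at most $4/b_{j-1}=1/(m^2b_j)$. The product of the gains is at least $1-7n/m^2>1/2$.

\item Decrease the width from $k_n$ to $100^{11}k$, and apply Proposition \ref{amp} eleven times. The width returns to $k$, and the product of the gains is at least $(3/2)^{11}>86$.

\item Apply the gadget consisting of one vertex with the list $C$, the marked sets $C^\pm$ and $k$ ports $(C^+,C^-)$. Its slack is $k-1$. At every input level $p$, its output level is $1/(2k)$, and by (\ref{der}) its gain is $-1/(2(1-p))$.
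\end{enumerate}
Denote the composite operation by $\mathcal T$. It returns both the width and the level to their initial values, and its gain satisfies
\begin{equation}\label{total}
|g|\geq\frac19\cdot\frac12\cdot86\cdot\frac12>2 .
\end{equation}

Let $G_0$ be a single vertex with the list $C$ and the marked sets $C^\pm$, and put $G_{h+1}=\mathcal T(G_h)$. We write $o$ for the root of $G_h$, and $\Lambda_h$ for the set of copies of $G_0$ at the bottom of the construction. These have distance at least $h$ from $o$. Each $v\in\Lambda_h\cup\{o\}$ has a list consisting of two marked sets. For a coloring $\sigma$, we put $\chi_v(\sigma)=\pm1$ according to the marked set that contains $\sigma_v$.

\begin{Thm}\label{dyn}
Every vertex of $G_h$ satisfies
\begin{equation}\label{sizes}
d_v+k-1\leq|L(v)|\leq Ak .
\end{equation}
Moreover, there is a smooth odd function $F:(-1,1)\to(-1,1)$ with $|F'(0)|>2$ whose iterates $F^h$ satisfy
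\begin{equation}\label{iter}
F^h(\theta)=\frac{\E\big[\chi_o\prod_{v\in\Lambda_h}(1+\theta\chi_v)\big]}{\E\big[\prod_{v\in\Lambda_h}(1+\theta\chi_v)\big]}
\end{equation}
for all $h\geq0$. Here $\E$ refers to the uniform measure on the colorings of $G_h$.
\end{Thm}

\noindent\texttt{Proof:} All widths in the construction are at least $k$, so all slacks are at least $k-1$. The lists in steps 2, 3 and 4 have size at most $2b_1\leq M$. In step 1, Bernoulli's inequality gives $(1-1/(2k))^k\geq1/2$, and so $\omega\geq2^{-U/2}$. Hence
$$t+M\leq2^{U/2}M+1+2k+M\leq(2^{U/2}+2)M=Ak.$$
This proves (\ref{sizes}). It also shows that all lists have size at most $q/2$, as was needed for renaming colors.

Suppose that the input of $\mathcal T$ has $p^\pm=(1\pm\theta)/(2k)$. The output message is a positive probability vector on $C$ which is constant on $C^+$ and on $C^-$. So its values are $(1\pm F(\theta))/(2k)$ for a smooth function $F$ with $|F|<1$. The symmetry of the gadgets makes $F$ odd, and $F'(0)$ is the gain in (\ref{total}).

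Finally, give the colors at each $v\in\Lambda_h$ the weights $1+\theta\chi_v$. Then every copy of $G_0$ has the message $(1\pm\theta)/(2k)$. By induction, $G_h$ has the message $(1\pm F^h(\theta))/(2k)$, which is (\ref{iter}). \hfill$\Box$

\medskip
We can now conclude by the usual argument for an unstable fixed point.

\medskip
\noindent\texttt{Proof of Theorem} \ref{main}: Put $\Delta_0=2A(m-1)^n$. Given $\Delta\geq\Delta_0$, let $k$ be the largest multiple of $(m-1)^n$ with $2Ak\leq\Delta$. Then $k\geq\Delta/(4A)$. For $\Delta\leq q\leq(1+\delta)\Delta$, we thus have
\begin{equation}\label{choice}
q\geq2Ak,\qquad k-1\geq\frac k2\geq\delta\Delta\geq q-\Delta .
\end{equation}

Since $|F'(0)|>2$, there is $\eta\in(0,1)$ with $|F(\eta)|\geq\eta$. As $F$ is odd and continuous, the image of $[-\eta,\eta]$ under $F$ contains $[-\eta,\eta]$. The same then holds for every iterate. So for each $h$, there is $\theta_h\in[-\eta,\eta]$ with $F^h(\pm\theta_h)=\pm\eta$.

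The product in (\ref{iter}) is positive and depends only on the colors in $\Lambda_h$. Hence $F^h(\theta)$ is a convex combination of the numbers $\E[\chi_o\mid\sigma|_{\Lambda_h}=\xi]$, where $\xi$ runs through the restrictions to $\Lambda_h$ of the colorings of $G_h$. It follows that there are two such restrictions $\xi_h,\xi'_h$ with
\begin{equation}\label{two}
\E[\chi_o\mid\xi_h]\geq\eta,\qquad \E[\chi_o\mid\xi_h']\leq-\eta .
\end{equation}
The two conditional probabilities of the event $\sigma_o\in C^+$ therefore differ by at least $\eta$.

Now replace the lists by precolored pendant vertices, and add their colors to both $\xi_h$ and $\xi_h'$. By (\ref{pin}), (\ref{sizes}) and (\ref{choice}), all degrees in the new graph are at most $q-(k-1)\leq\Delta$. The two partial colorings are extendable, and they differ only on $\Lambda_h$. Every edge outside the complete graphs of step 1 is a bridge, which proves the statement about blocks. \hfill$\Box$

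\begin{Rmk}
One has $U<10^{340000}$ and $\delta>2^{-U}$. We chose the constants to keep the estimates short and made no attempt to optimize them.
\end{Rmk}

In the language of lists, the construction gives a phase transition.

\begin{Cor}
There is an infinite connected list graph of bounded degree, with $|L(v)|\geq(1+\delta)d_v+2$ for all $v$, whose uniform coloring model has more than one Gibbs measure.
\end{Cor}

\noindent\texttt{Proof:} Identify $G_0$ with the root of $G_1$. Applying $\mathcal T$ repeatedly identifies $G_h$ with an induced list subgraph of $G_{h+1}$, to which the remaining vertices are attached only at $\Lambda_h$. Let $G_\infty$ be the union. It satisfies (\ref{sizes}), and $k-1\geq k/8+2\geq\delta d_v+2$.

Extend $\xi_h$ and $\xi_h'$ to colorings of $G_\infty$, and use them as boundary conditions for the finite set $V(G_h)\setminus\Lambda_h$. By compactness, both sequences of measures have weak limit points, and these are Gibbs measures. By (\ref{two}), they give different expectations to $\chi_o$. \hfill$\Box$

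\section{Curvature bounds on the space of colorings}\label{curv}

In this section, we fix $k$ and let $h$ grow. Let $\mu$ be the uniform measure on the set $\Omega$ of colorings of $G_h$, let $d_H$ be the Hamming distance on $\Omega$, and put $N=|V(G_h)|$. Since $N\leq|V(G_1)|^h$, we have
$$2^h\geq N^\gamma,\qquad\text{where }\gamma:=\frac{\log2}{\log|V(G_1)|}>0.$$
Our test function is $\psi=\sum_{v\in\Lambda_h}\chi_v$, which is $2$-Lipschitz for $d_H$. Differentiating (\ref{iter}) at $\theta=0$ gives
\begin{equation}\label{cov}
|\Cov_\mu(\chi_o,\psi)|=|F'(0)|^h\geq N^\gamma .
\end{equation}

\subsection{Local Markov chains}

Blanca et al. \cite{Blanca} and Liu \cite{Liu} showed that contracting couplings bound sums of influences. We combine their argument with (\ref{cov}).

\begin{Thm}\label{kappa}
Let $P$ be a Markov kernel on $\Omega$ that is reversible with respect to $\mu$. Suppose that one step recolors at most $b$ vertices, and recolors any given vertex with probability at most $b/N$. Let $\rho$ be a metric with $d_H\leq\rho\leq Kd_H$. Then the curvature of $P$ on $(\Omega,\rho)$ satisfies
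$$\kappa\leq\frac{2b^2K}{N^{1+\gamma}}.$$
\end{Thm}

\noindent\texttt{Proof:} We may assume that $\kappa>0$. By (\ref{lip}), the function $\psi_i=P^i\psi$ has Lipschitz constant at most $2(1-\kappa)^i$ for $\rho$. In particular, it converges to $\E_\mu\psi$. Let $(X_0,X_1)$ be one step of the stationary chain. By reversibility,
\begin{align*}
\Cov_\mu(\chi_o,\psi)&=\sum_{i\geq0}\E_\mu\big[\chi_o\,(\psi_i-P\psi_i)\big]\\
&=\frac12\sum_{i\geq0}\E\big[(\chi_o(X_1)-\chi_o(X_0))(\psi_i(X_1)-\psi_i(X_0))\big].
\end{align*}
The first factor has absolute value at most $2$, and it is nonzero with probability at most $b/N$. The second has absolute value at most $2(1-\kappa)^iKb$. So (\ref{cov}) gives $N^\gamma\leq2b^2K/(N\kappa)$. \hfill$\Box$

\begin{Rmk}
The Glauber dynamics has $b=1$. Flip dynamics with components of bounded size, as in \cite{Vig, CV}, satisfy the hypothesis with $b$ independent of $N$. So none of these chains has curvature at least a positive constant times $1/N$ on our examples, even if the metric may distort $d_H$ by a factor $N^{o(1)}$.
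\end{Rmk}

\subsection{Transportation distance and complex zeros}

Coupling independence requires a bound, uniform in the size of the graph, on the transportation distance between the measures obtained by fixing one vertex in two ways. It is the hypothesis of the counting algorithm of Chen-Feng-Guo-Zhang-Zou \cite{CFGZZ}. It fails for our examples.

\begin{Cor}
There are colors $c,c'\in C$ such that, for the Hamming distance,
$$W_1\big(\mu(\cdot\mid\sigma_o=c),\ \mu(\cdot\mid\sigma_o=c')\big)\geq N^\gamma .$$
\end{Cor}

\noindent\texttt{Proof:} The color of $o$ is uniform on $C$. So $2\Cov_\mu(\chi_o,\psi)$ is the average of $\E[\psi\mid\sigma_o=c]-\E[\psi\mid\sigma_o=c']$ over $c\in C^+$ and $c'\in C^-$. By (\ref{cov}), one of these differences has absolute value at least $2N^\gamma$. Now apply (\ref{kant}) to $\pm\psi/2$. \hfill$\Box$

\medskip
Zero-free regions also bound sums of influences, see Chen-Liu-Vigoda \cite{CLV}. Accordingly, the partition functions of our examples, as functions of external fields, have zeros arbitrarily close to the unweighted model.

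\begin{Cor}
If the polynomial
$$Z(z,\theta)=\sum_{\sigma\in\Omega}(1+z\chi_o(\sigma))\prod_{v\in\Lambda_h}(1+\theta\chi_v(\sigma))$$
has no complex zero with $|z|<r$ and $|\theta|<r$, then $r\leq N^{-\gamma/2}$.
\end{Cor}

\noindent\texttt{Proof:} Let $Q(\theta)$ be the rational function on the right of (\ref{iter}). Since $Z(0,\theta)\neq0$, it is holomorphic for $|\theta|<r$. The identity $Z(z,\theta)=Z(0,\theta)(1+zQ(\theta))$ then forces $|Q|\leq1/r$ on this disc. Cauchy's estimate and (\ref{cov}) give $N^\gamma\leq|Q'(0)|\leq r^{-2}$. \hfill$\Box$

\medskip
Let $\alpha_*$ be the infimum of the numbers $\alpha$ such that, for large $\Delta$, strong spatial mixing holds on all graphs of maximum degree $\Delta$ whenever $q\geq\alpha\Delta$. Theorem \ref{main} shows that $\alpha_*>1$. Its value remains to be determined. Since our construction depends on neighborhoods that overlap almost completely, it also leaves open whether the corresponding constant for triangle-free graphs equals $1$.

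\end{document}
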